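# Quasi-isometric rigidity of product decompositions of CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the de Rham decomposition of a CAT(0) group is a quasi-isometry invariant. More generally, let $Y$ be a proper CAT(0) space without Euclidean factor whose isometry group acts cocompactly, minimally and without fixed point at infinity. Then every quasi-isometry from $Y$ to a product of two arbitrary metric spaces is uniformly close to a product map. The proof uses support sets of top dimensional homology classes. It assumes neither rank rigidity nor geodesic completeness.

## 1. Introduction

### 1.1. Summary of results

A map $f$ between metric spaces is an *$L$-quasi-isometric embedding* if
$$L^{-1}d(x,y)-L\le d(f(x),f(y))\le L\,d(x,y)+L$$
for all $x,y$. It is an *$L$-quasi-isometry* if, in addition, its image is $L$-dense.

A sufficiently symmetric space of nonpositive curvature splits uniquely into a Euclidean factor and irreducible factors. A basic problem is whether quasi-isometries respect this de Rham decomposition. This has been established in the following settings.

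- Symmetric spaces and Euclidean buildings: [KLe].
- Universal covers of closed nonpositively curved manifolds, and products of spaces of "coarse type I or II": [KKL].
- Cube complexes with a cocompact essential action: this follows from [KKL] and [CS], as observed at the end of [Hua, §5].
- CAT(0) groups quasi-isometric to products of non-elementary hyperbolic spaces: [Mar].

The product theorem of Kapovich, Kleiner and Leeb [KKL] requires each factor to resemble either a space with a rank one geodesic, or a higher rank symmetric space or building. For manifolds and cube complexes this dichotomy comes from rank rigidity [Bal, BS, CS]. For general CAT(0) spaces rank rigidity is a conjecture [BB], and it concerns only geodesically complete spaces. To our knowledge, it was open even whether a CAT(0) space with a geometric action which is quasi-isometric to a product must contain a coarsely dense convex product. We solve the problem for all CAT(0) groups.

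**Definition 1.1.** A proper CAT(0) space $Y$ is *admissible* if $\operatorname{Isom}(Y)$ acts cocompactly, preserves no nonempty closed convex proper subset, and fixes no point of $\partial Y$.

Every CAT(0) group acts geometrically on an admissible space (Lemma 6.1). An admissible space has a de Rham decomposition (Theorem 2.3).

**Theorem 1.2.** *Let $Y$ be admissible with no Euclidean factor. For every $L$ there is $D=D(Y,L)$ with the following property. If $A,B$ are metric spaces and $\phi\colon Y\to A\times B$ is an $L$-quasi-isometry, then there are an isometric splitting $Y=Y_A\times Y_B$ and $D$-quasi-isometries $f_A\colon Y_A\to A$, $f_B\colon Y_B\to B$ such that $d(\phi,f_A\times f_B)\le D$.*

Nothing is assumed about $A$ and $B$. In particular, the theorem shows that both are quasi-isometric to CAT(0) spaces.

**Theorem 1.3.** *Let $X=\mathbb R^m\times X_1\times\dots\times X_k$ and $Y=\mathbb R^{m'}\times Y_1\times\dots\times Y_l$ be de Rham decompositions of admissible spaces, and let $f\colon X\to Y$ be an $L$-quasi-isometry. Then $m=m'$ and $k=l$. After reindexing, there are $D$-quasi-isometries $f_i\colon X_i\to Y_i$ with*
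$$d(\mathrm{pr}_i\circ f,\ f_i\circ \mathrm{pr}_i)\le D,$$
*where $D=D(X,Y,L)$.*

**Corollary 1.4.** *Let $\Gamma$ act geometrically on a proper CAT(0) space $X$. Then $\Gamma$ is quasi-isometric to a product of two unbounded metric spaces if and only if some coarsely dense closed convex subset of $X$ is isometric to such a product.*

**Corollary 1.5.** *Let $\Gamma_1,\Gamma_2,\Delta$ be CAT(0) groups. If $\Gamma_1\times\Delta$ and $\Gamma_2\times\Delta$ are quasi-isometric, then so are $\Gamma_1$ and $\Gamma_2$.*

*Remark.* The condition on fixed points at infinity cannot be dropped. Take linearly independent $\alpha_1,\alpha_2\in\mathbb R^2$ with $\langle\alpha_1,\alpha_2\rangle>0$, and give $\mathbb R^2\times\mathbb R^2$ the homogeneous metric
$$|da|^2+e^{-2\langle\alpha_1,a\rangle}dx_1^2+e^{-2\langle\alpha_2,a\rangle}dx_2^2$$
(compare [AW]). Let $e_i$ be the unit vector along $x_i$. The curvature operator is
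$$-(\alpha_1\wedge e_1)^2-(\alpha_2\wedge e_2)^2-\langle\alpha_1,\alpha_2\rangle(e_1\wedge e_2)^2.$$
It is nonpositive, and its image acts irreducibly on the tangent space. So this is an irreducible Hadamard manifold. Changing the inner product on the $a$-plane shows that it is bi-Lipschitz to $\mathbb H^2\times\mathbb H^2$.

### 1.2. Sketch of proofs

Following Bestvina, Kleiner and Sageev [BKS], Huang [Hua] replaces top dimensional quasiflats by support sets of homology classes, and extracts rigidity from the way these sets intersect. We apply this idea in asymptotic cones, where it can be combined with the Künneth formula. Call a quasi-isometry $Y\to A\times B$ a *splitting*.

*Step 1.* The support sets through a point of an asymptotic cone define a preorder on the points infinitesimally close to it. Every splitting factors this preorder. As in Hashimoto's refinement theorem for posets [Has], these factorizations are compatible, and for dimension reasons there are only finitely many.

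*Step 2.* Suppose that some top dimensional quasiflat is coarsely a product for a given splitting. Then the factorization in Step 1 determines the splitting up to bounded distance. Hence a finite index subgroup of $\operatorname{Isom}(Y)$ preserves the splitting.

*Step 3.* We translate such quasiflats from far out in the $A$-direction back to the base point. In the limit we find a convex function which does not increase in the $B$-directions. This forces an isometric splitting of $Y$. The model here is the $\epsilon$-splitting of support sets in [BKS] and [Hua, §3.3]. The tools are the visibility theorem of Kleiner and Lang [KLa] and limit operators at infinity [PS, GS].

*Step 4.* A continuity argument inside a flat shows that the hypothesis of Step 2 always holds.

### 1.3. Organization of the paper

Section 2 states the results that we quote. Section 3 treats invariant subsets of the boundary, and Section 4 treats support sets. We prove Theorem 1.2 in Section 5 and deduce the other results in Section 6.

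## 2. Preliminaries

Balls $B(p,r)$ and neighbourhoods $N_r(S)$ are closed. Products carry the $\ell^2$ metric. Homology is singular with coefficients in $\mathbb Z/2$.

We fix a non-principal ultrafilter $\omega$ on $\mathbb N$. The phrase "almost all $k$" and the symbol $\lim_k$ refer to $\omega$. An asymptotic cone of $Y$ is a limit $\lim_k(Y,d/\lambda_k,p_k)$ with $\lambda_k\to\infty$. We write $S_\omega$ for the limit of a subset $S$, or of subsets $S_k$.

### 2.1. Cocompact CAT(0) spaces

Let $Y$ be an unbounded proper CAT(0) space with cocompact isometry group and base point $y_0$. Its *rank* $n$ is the largest dimension of an isometrically embedded Euclidean space.

A *flat*, an *$L$-quasiflat* and an *$n$-cell* are images of $\mathbb R^n$ under an isometric, an $L$-quasi-isometric and a bi-Lipschitz embedding, respectively. Thus they always have top dimension. The boundary $\partial Y$ carries the cone topology unless the Tits metric is mentioned. We write $\Lambda(S)\subset\partial Y$ for the limit set of $S\subset Y$.

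**Theorem 2.1** ([Kle, Theorems A and C]). *The rank is finite and is a quasi-isometry invariant. The Tits boundary has dimension $n-1$. Every asymptotic cone $Z$ of $Y$ is a CAT(0) space whose compact subsets have covering dimension at most $n$. Moreover $H_j(U,V)=0$ for $j>n$ and all open sets $V\subset U\subset Z$.*

The last assertion holds with any coefficients, because a small geodesic homotopy pushes a compact set through an $n$-dimensional nerve. See also [Hua, Remark 3.3].

**Theorem 2.2** ([KLa]). *Let $Q\subset Y$ be an $L$-quasiflat.*

1. *$\Lambda(Q)$ is compact in the Tits metric.*
2. *For every $\epsilon>0$ there is $r=r(Y,L,\epsilon)$ with the following property. If $p\in Y$, $x\in Q$ and $d(p,x)\ge r$, then $d(x,[p,\xi))\le\epsilon\, d(p,x)$ for some $\xi\in\Lambda(Q)$.*

For $n\ge2$ these are Theorems 1.4 and 1.5 of [KLa], applied to the quasi-minimizing cycle of controlled density that [KLa, §3] associates with $Q$. For $n=1$ the space is Gromov hyperbolic, and both assertions follow from the Morse lemma.

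**Theorem 2.3** ([CM]). *Let $Y$ be admissible.*

1. *There is a unique splitting $Y=\mathbb R^m\times Y_1\times\dots\times Y_l$ with each $Y_j$ unbounded, irreducible and not a line. Isometries preserve it up to permuting the $Y_j$. Each $Y_j$ is admissible, and so is $\prod_jY_j$.*
2. *If $m=0$, every finite index subgroup $G\le\operatorname{Isom}(Y)$ acts cocompactly, minimally and without fixed point at infinity.*

The splitting and the minimality of its factors are [CM, Proposition 1.5 and Theorem 1.9]. A point of $\partial Y_j$ fixed by $\operatorname{Isom}(Y_j)$ would have an $\operatorname{Isom}(Y)$-orbit consisting of finitely many pairwise orthogonal points, whose barycentre would be fixed. For (2), apply [CM, Theorem 1.10], for each $j$, to a finite index normal subgroup of $\operatorname{Isom}(Y_j)$ contained in $G$.

We also recall that rank is additive under products; see [KLe, Lemma 2.3.8].

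### 2.2. Coarse splittings

An *$L$-splitting* of $Y$ is an $L$-quasi-isometry $\phi=(\pi_A,\pi_B)\colon Y\to A\times B$. Put $d_A(x,y)=d(\pi_Ax,\pi_Ay)$, and define $d_B$ likewise. For $x,y\in Y$ choose $\mu(x,y)\in Y$ whose image is within $L$ of $(\pi_Ax,\pi_By)$. We name the splitting by the map $\mu$.

Write $x\approx y$ if $d(x,y)$ is bounded by a constant depending only on the fixed data. Up to multiplicative and additive constants,
$$d(\mu(x,y),\mu(x',y'))\asymp d_A(x,x')+d_B(y,y').$$
Also $\mu(x,x)\approx x$ and $\mu(\mu(x,y),z)\approx\mu(x,z)\approx\mu(x,\mu(y,z))$.

Put $d(\mu,\nu)=\sup_{x,y}d(\mu(x,y),\nu(x,y))$. An isometry $g$ carries $\mu$ to the splitting $g\mu$ given by $\phi\circ g^{-1}$. In an asymptotic cone $Z$, a splitting induces a bi-Lipschitz homeomorphism onto a product. The induced map $Z\times Z\to Z$ is again denoted by $\mu$.

If $Y$ is admissible without Euclidean factor, a splitting is *standard* if it is an isometric splitting $Y=Y'\times Y''$, where a factor may be a point. By Theorem 2.3, standard splittings are groupings of the de Rham factors, so there are finitely many.

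A set $Q\subset Y$ is a *$D$-rectangle* for $\mu$ if $\mu(Q\times Q)\subset N_D(Q)$. It is a *rectangle* if this holds for some $D$. A set $\Sigma$ is an *$L$-retract* if there is a map $\rho\colon Y\to\Sigma$ such that $d(\rho x,\rho y)\le L\,d(x,y)+L$ on $Y$ and $d(\rho x,x)\le L$ on $\Sigma$.

**Lemma 2.4.** *For every $L$ there is $L'$ such that the following hold. Every $L$-quasiflat is an $L'$-retract. If $Q,Q'$ are $L$-quasiflats and $L$-rectangles for an $L$-splitting $\mu$, then $\mu(Q\times Q')$ is an $L'$-retract.*

*Proof.* Extend the coordinates of a quasi-inverse $Q\to\mathbb R^n$ to $Y$ by McShane's formula. Composing with the parametrization of $Q$ gives a coarse retraction $\rho_Q$. For the second assertion, fix $q\in Q$ and $q'\in Q'$ and use
$$y\mapsto\mu\big(\rho_Q\,\mu(y,q),\ \rho_{Q'}\,\mu(q',y)\big).$$
If $y=\mu(x,x')$ with $x\in Q$ and $x'\in Q'$, then $\mu(y,q)$ is close to $Q$ and $\mu(q',y)$ is close to $Q'$. So this map moves $y$ a bounded amount. ∎

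## 3. Invariant sets at infinity

In this section $Y$ is admissible and unbounded, and has no Euclidean factor. Let $G\le\operatorname{Isom}(Y)$ have finite index.

A continuous convex function $u$ *descends towards* $\xi\in\partial Y$ if it is non-increasing along one ray to $\xi$, and hence along every such ray. The set of these $\xi$ is closed.

The first lemma is essentially due to Caprace and Monod. Ricks [Ric] uses their result in the same way.

**Lemma 3.1.** *Let $M\subset\partial Y$ be nonempty and $G$-invariant. There is a $G$-invariant isometric splitting $Y=Y_M\times Y'$ with $M\subset\partial Y_M$ and with the following property. Every continuous convex function which descends towards all points of $M$ is constant on each fibre $Y_M\times\{y'\}$.*

*Proof.* Let $C_0$ be the closed convex hull of the rays from $y_0$ to $M$. If $C$ is closed and convex with $M\subset\partial C$, then $d(\cdot,C)\le d(y_0,C)$ on these rays, and hence on $C_0$. So $\partial C_0\subset\partial C$. It follows that $\partial C_0$ is $G$-invariant.

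Since $G$ has no fixed point at infinity, $\partial C_0$ has intrinsic circumradius greater than $\pi/2$, by [BL, Proposition 1.4]. Under this condition, [CM, Proposition 3.6] gives the following. There exist minimal closed convex sets with boundary $\partial C_0$, and they are the fibres $Y_M\times\{y'\}$ of a closed convex product $Y_M\times Y'$. This product is $G$-invariant, so it equals $Y$.

Let $u$ be as in the statement, and let $y$ lie in a fibre. The intersection of that fibre with $\{u\le u(y)\}$ is closed and convex. Its boundary contains $M$, and therefore contains $\partial C_0$. By minimality it is the whole fibre. As $y$ was arbitrary, $u$ is constant on the fibre. ∎

Let $d_M$ denote the distance between $Y_M$-coordinates. The estimate in the next proof is a form of $\pi$-convergence [PS].

**Lemma 3.2.** *Let $g_k\in G$ and $y_k=g_k^{-1}y_0$, and suppose $\lim_kd(y_0,y_k)=\infty$. Define $T\colon\partial Y\to\partial Y$ by $T\xi=\lim_kg_k\xi$. If $M$ lies in the closure of $T(\partial Y)$, then*
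$$\theta:=\lim_k\frac{d_M(y_0,y_k)}{d(y_0,y_k)}=0.$$

*Proof.* Put $\zeta=\lim_ky_k$, $p=\lim_kg_ky_0$ and $q=T\zeta$. Normalize Busemann functions to vanish at $y_0$, and let $u=b_p+b_q$. We first show that $u$ descends towards every point $T\xi$.

Let $c$ and $c_k$ be the rays to $\xi$ from $y_0$ and $y_k$. Then $\lim_kg_kc_k$ is the ray $\rho$ from $y_0$ to $T\xi$. Let $s$ be the asymptotic slope of the convex function $b_\zeta$ along rays to $\xi$. Then $b_\zeta(c_k(t))-b_\zeta(y_k)\le st$. Applying $g_k$ and passing to the limit gives
$$b_q(\rho(t))\le st.$$

Put $R_k=d(y_0,y_k)$, and note that $d(c(t),c_k(t))\le R_k$. The CAT(0) quadrilateral inequality for $y_0,y_k,c_k(t),c(t)$ gives
$$d(y_0,c_k(t))^2+d(y_k,c(t))^2\le2R_k^2+2t^2.$$
Hence
$$\big(d(y_0,c_k(t))-R_k\big)+\big(d(y_k,c(t))-R_k\big)\le t^2/R_k.$$
In the limit, $b_p(\rho(t))+b_\zeta(c(t))\le0$. Thus $u(\rho(t))\le st-b_\zeta(c(t))=o(t)$. By convexity, $u\circ\rho$ is non-increasing.

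So $u$ descends towards all of $M$, and is constant on the $Y_M$-fibres by Lemma 3.1. The $Y_M$-components of the unit speed rays to $\zeta$ and $p$ have speed $\theta$. This speed is a continuous $G$-invariant function on $\partial Y$, so it is $\theta$ for $q$ as well.

Suppose $\theta>0$. On a fibre, $u$ equals $\theta(b_{p_1}+b_{q_1})$ plus a constant, for some $p_1,q_1\in\partial Y_M$. So $b_{p_1}+b_{q_1}$ is constant on $Y_M$. The rays from any point of $Y_M$ to $p_1$ and $q_1$ then form a line, because $b_{p_1}$ changes at unit rate along their union. These parallel lines cover $Y_M$, which therefore splits off $\mathbb R$ [BH, II.2.14]. This is a contradiction. ∎

**Corollary 3.3.** *For every quasiflat $Q$ there are $g_1,\dots,g_N\in G$ such that $\bigcap_jN_R(g_jQ)$ is bounded for every $R$. Moreover, every point of every asymptotic cone of $Y$ is the intersection of finitely many flats.*

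*Proof.* The set $M=\bigcap_{g\in G}g\Lambda(Q)$ is $G$-invariant, and it is Tits-compact by Theorem 2.2(1). Suppose that it is nonempty. Choose $g_k\in G$ such that $g_k^{-1}y_0$ tends to infinity within bounded distance of a $Y_M$-fibre. Then $\theta=1$.

For $\xi\in M$, let $\eta\in M$ be the limit of $g_k^{-1}\xi$ in the Tits metric. Then $T\eta=\xi$. So $M\subset T(\partial Y)$, contradicting Lemma 3.2.

Thus $M=\emptyset$. Since $\partial Y$ is compact, finitely many sets $g_j\Lambda(Q)$ already have empty intersection. This proves the first assertion.

If $Q$ is a flat, the function $\max_jd(\cdot,g_jQ)$ is convex and proper. So it is at least $\epsilon\, d(\cdot,y_0)-c$ for some $\epsilon,c>0$. Move these $N$ flats by isometries to the points of a sequence representing the given point of the cone. Their limits meet in exactly that point. ∎

## 4. Support sets in asymptotic cones

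### 4.1. Stability

In this subsection $Y$ is any space as in Section 2.1.

Let $\sigma$ be a singular chain in a metric space $W$. At each point $x$ off the image of $\partial\sigma$, it defines a class $\sigma(x)\in H_*(W,W\setminus\{x\})$. As in [Hua, Definition 3.1], the *support* of $\sigma$ is the set where $\sigma(x)\ne0$.

Call $E\subset W$ *essential* if, for all $x\in E$ and $R>0$, there is a chain $\sigma$ in $E$ whose boundary misses $B(x,R)$ and which satisfies $\sigma(x)\neq0$. This property is invariant under bi-Lipschitz homeomorphisms of $W$.

**Lemma 4.1.** *Let $Z$ be an asymptotic cone of $Y$.*

1. *A product of essential sets is essential. The projection of an essential subset of $A\times B$ to either factor is essential.*
2. *An $n$-cell $Q\subset Z$ is essential. Near each of its points, it is the support of its local fundamental class.*
3. *If $E\subset Z$ is essential and lies in a bounded neighbourhood of a Lipschitz retract $\Sigma$ of $Z$, then $E\subset\Sigma$.*

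*Proof.* (1) For products, take cross products of chains and use the Künneth formula.

For projections, let $(a,b)\in E$, and put $A_0=\pi_AE$ and $B_0=\pi_BE$. Take a chain in $E$ which is nonzero at $(a,b)$ and whose boundary misses $B(a,R)\times B(b,R)$. Its relative class in $A_0\times B_0$ is a finite sum
$$\textstyle\sum_i\alpha_i\otimes\beta_i\in H_*(A_0,A_0\setminus B(a,R))\otimes H_*(B_0,B_0\setminus B(b,R)).$$
Since $\sum\alpha_i(a)\otimes\beta_i(b)\ne0$, some $\alpha_i(a)$ is nonzero.

(2) This is the argument of [Hua, Lemma 3.2]. McShane extension gives a retraction $\rho\colon Z\to Q$. Let $\sigma$ be a chain in $Q$ which generates $H_n(Q,Q\setminus\{x\})$ and whose boundary is far from $x$. Put $K=\rho^{-1}(x)$. Applying $\rho$ shows that $\sigma\ne0$ in $H_n(Z,Z\setminus K)$.

Suppose $\sigma(x)=0$. Then $\sigma$ vanishes in $H_n(Z,Z\setminus K_1)$, where $K_1=K\cap B(x,\epsilon)$ and $\epsilon$ is small. It also vanishes in $H_n(Z,Z\setminus K_2)$, where $K_2=\{z\in K\mid d(z,x)\ge\epsilon\}$, because it misses $K_2$. By Theorem 2.1, $H_{n+1}(Z,Z\setminus(K_1\cap K_2))=0$. The Mayer–Vietoris sequence now gives $\sigma=0$ in $H_n(Z,Z\setminus K)$, a contradiction. The same argument applies at the points of $Q$ near $x$, and $\sigma$ vanishes off $Q$.

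(3) The retraction $\rho$ onto $\Sigma$ moves points of $E$ by at most some constant $c$. Let $x\in E\setminus\Sigma$. Take a chain $\sigma$ in $E$ with $\sigma(x)\ne0$ whose boundary misses $B(x,c)$. The geodesic homotopy from $\sigma$ to $\rho\sigma$ keeps the boundary away from $x$. So $\sigma(x)=(\rho\sigma)(x)=0$, a contradiction. ∎

The next proposition turns information about cones into uniform bounds in $Y$.

**Proposition 4.2.** *For every $L$ there are $D,\epsilon>0$ with the following property. Let $\mu$ be an $L$-splitting, let $Q,Q'$ be $L$-quasiflats, let $\Sigma$ be an $L$-retract, and let $p\in Y$. Put*
$$\delta(r)=\sup\{d(\mu(x,x'),\Sigma)\mid x\in Q\cap B(p,r),\ x'\in Q'\cap B(p,r)\},$$
*with $\sup\emptyset=0$. If $\delta(2r)<\epsilon r$, then $\delta(r)\le D$.*

*Proof.* We claim that there is $D=D(Y,L)$ such that
$$\delta(r)>D\quad\Longrightarrow\quad\delta(r+D\delta(r))\ge2\delta(r).$$
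If not, for each $k$ there are data with $\delta_k:=\delta(r_k)>k$ and $\delta(r_k+k\delta_k)<2\delta_k$. Choose $x_k,x'_k$ in the definition of $\delta(r_k)$ such that $w_k=\mu_k(x_k,x_k')$ has distance at least $\delta_k/2$ from $\Sigma_k$.

Rescale by $1/\delta_k$. Let $A_\omega$ be the limit of the first factors based at $\pi_Ax_k$. Let $B_\omega$ be the limit of the second factors based at $\pi_Bx'_k$.

The cone of $Y$ based at $(x_k)$ has first factor $A_\omega$ and contains the $n$-cell $Q_\omega$. By Lemma 4.1, $\pi_A(Q_\omega)$ is essential in $A_\omega$. Similarly, using the cone based at $(x_k')$, the set $\pi_B(Q'_\omega)$ is essential in $B_\omega$.

The cone based at $(w_k)$ is bi-Lipschitz to $A_\omega\times B_\omega$. In it, the set $E=\pi_A(Q_\omega)\times\pi_B(Q'_\omega)$ is essential. It lies within distance $2$ of the Lipschitz retract $\Sigma_\omega$. Hence $E\subset\Sigma_\omega$. But $E$ contains the base point, which has distance at least $1/2$ from $\Sigma_\omega$. This proves the claim.

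Now suppose $\delta(r)>D$. Put $r_0=r$ and $r_{i+1}=r_i+D\delta(r_i)$, and choose $i$ with $r_i\le2r<r_{i+1}$. Since $\delta(r_j)$ at least doubles at each step,
$$r<r_{i+1}-r_0\le2D\delta(r_i)\le2D\delta(2r).$$
So we may take $\epsilon=1/(2D)$. ∎

**Corollary 4.3.** *Keep this notation. Let $Z$ be the cone with base points $p_k$ and scales $\lambda_k$. Suppose that $\mu(z,z')\in\Sigma_\omega$ for all $z\in Q_\omega$ and $z'\in Q'_\omega$ within distance $2s>0$ of the base point. Then, taking $p=p_k$, we have $\delta(s\lambda_k)\le D$ for almost all $k$. If $p_k$ is constant, then $\mu(Q\times Q')\subset N_D(\Sigma)$.*

*Proof.* The hypothesis gives $\lim_k\delta(2s\lambda_k)/\lambda_k=0$. ∎

### 4.2. The order defined by support sets

From here to the end of Section 5, $Y$ is admissible and unbounded, and has no Euclidean factor. Fix an asymptotic cone $Z$ and any point $o\in Z$.

An *infinitesimal point* is a sequence $z=(z_k)$ converging to $o$. Two such sequences are identified if they agree for almost all $k$. We write $z\in S$ if $z_k\in S$ for almost all $k$, and we denote the constant sequence by $o$.

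We use the following principle without further comment. If a property holds for all tuples of infinitesimal points of given sets, then it holds for all tuples of points of these sets near $o$. Otherwise one could choose counterexamples converging to $o$.

Put $H=H_*(Z,Z\setminus\{o\})$. For $\gamma\in H$, the classes $\gamma(x)$ are defined for $x$ near $o$, and their germ does not depend on the representing chain. Define
$$K_z=\{\gamma\in H\mid\gamma(z_k)=0\text{ for almost all }k\},\qquad P=\{z\mid K_z\ne H\}.$$
Each $K_z$ is a linear subspace, and $K_o=0$. For $z,z'\in P$, write $z\le z'$ if $K_z\subset K_{z'}$. This means that every support containing $z'$ contains $z$. Write $z\sim z'$ if $K_z=K_{z'}$.

By Lemma 4.1(2), the infinitesimal points of an $n$-cell through $o$ form a downward closed subset of $P$. So Corollary 3.3 gives
$$z\le o\ \Longrightarrow\ z=o.\tag{4.4}$$

A *decomposition* of $Z$ is a homeomorphism onto a product $A\times B$ of metric spaces. We name it by the map $\mu((a,b),(a',b'))=(a,b')$. Write $o=(a_0,b_0)$, and identify $A$ and $B$ with the *leaves* $A\times\{b_0\}$ and $\{a_0\}\times B$. The maps $r_Az=\mu(z,o)$ and $r_Bz=\mu(o,z)$ retract $Z$ onto the leaves.

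**Lemma 4.5.** *The following hold, and so do their analogues for $B$.*

1. *The map $r_A$ sends $P$ to $P$ and preserves the order, and $r_Az\le z$.*
2. *If $z\in P\cap A$ and $z'\in P\cap B$, then $\mu(z,z')$ lies in $P$ and is a least upper bound of $z$ and $z'$.*
3. *$P\cap A$ is downward closed, and it contains every least upper bound of any of its nonempty subsets.*

*Proof.* Define $H_A$, $K_a$ and $P(A)$ for $(A,a_0)$ as above, and likewise for $(B,b_0)$. By the Künneth formula, $H=H_A\otimes H_B$. We claim that for every infinitesimal point $(a,b)$,
$$K_{(a,b)}=K_a\otimes H_B+H_A\otimes K_b.$$
The inclusion $\supset$ is clear. Let $\gamma$ lie outside the right side. Modulo the right side, $\gamma=\sum_{i=1}^r\alpha_i\otimes\beta_i$ with $r\ge1$, where the $\alpha_i$ are independent modulo $K_a$ and the $\beta_i$ are independent modulo $K_b$. Over $\mathbb Z/2$ there are only finitely many linear combinations. So for almost all $k$, both families $\alpha_i(a_k)$ and $\beta_i(b_k)$ are independent. Then $\gamma(a_k,b_k)\ne0$, which proves the claim.

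It follows that $P=P(A)\times P(B)$, with the product preorder. Indeed, suppose $(a,b)\le(a',b')$ and $\alpha\in K_a$. Choose $\beta\notin K_{b'}$. Then $\alpha\otimes\beta\in K_{(a,b)}\subset K_{(a',b')}$, so $\alpha\in K_{a'}$. Thus $a\le a'$, and similarly $b\le b'$. The converse is immediate.

Since $a_0$ and $b_0$ are least elements, (1) and (2) follow. If $(a',b')\le(a,b_0)$, then $(a_0,b')\le o$, so $b'=b_0$ by (4.4). Thus $P\cap A$ is downward closed. Finally, if $w$ is a least upper bound of a subset of $P\cap A$, then $r_Aw$ is also an upper bound. So $w\le r_Aw$, and $w\in A$. ∎

### 4.3. Tangent decompositions

Let $\mu$ and $\nu$ be decompositions with leaves $A,B$ and $A',B'$. They are *tangent along* an $n$-cell $Q\ni o$ if $Q\cap A\subset A'$ and $Q\cap B\subset B'$ near $o$. They are *tangent* if this holds for every $n$-cell through $o$.

**Lemma 4.6.** *Tangency along $Q$ is an equivalence relation. If $\mu$ and $\nu$ are tangent along $Q$ and $Q'$, then $\nu(z,z')\in\mu(Q\times Q')$ for all $z\in Q$ and $z'\in Q'$ near $o$.*

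*Proof.* Let $z\in Q$ be infinitesimal. It is a least upper bound of $r_Az\in Q\cap A'$ and $r_Bz\in Q\cap B'$. So $z\sim\nu(r_Az,r_Bz)$, which gives
$$r_{A'}z\sim r_Az,\qquad r_{B'}z\sim r_Bz.$$
If $z\in A'$, then $z\sim r_Az$, so $z\in A$. The same holds for $B$. Hence tangency along $Q$ means that the traces of corresponding leaves on $Q$ have equal germs. This is an equivalence relation.

Now let $z\in Q$ and $z'\in Q'$ be infinitesimal, and put $w=\nu(z,z')$. By the displayed relations and Lemma 4.5(2), $w\sim\mu(z,z')$. So $r_Aw\sim r_Az\le z$ and $r_Bw\sim r_Bz'\le z'$. Therefore $r_Aw\in Q$ and $r_Bw\in Q'$. Since $w=\mu(r_Aw,r_Bw)$, the lemma follows. ∎

Given decompositions $\mu_1,\dots,\mu_m$, a *sector* is the intersection of a choice of one leaf from each. Different choices count as different sectors.

**Lemma 4.7.**

1. *Let $W$ be a sector and $Q$ an $n$-cell through $o$. If $Q\cap W$ contains an infinitesimal point other than $o$, then every neighbourhood of $o$ in $Q\cap W$ contains an arc.*
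2. *Let $W_1,\dots,W_h$ be different sectors, and let $Q_1,\dots,Q_h$ be $n$-cells through $o$. If every neighbourhood of $o$ in $Q_i\cap W_i$ contains a topological $d_i$-cube, then $\sum d_i\le n$.*

*Proof.* (1) Let $r$ be the composition of the retractions onto the chosen leaves. It fixes $W$ pointwise. Each retraction moves an infinitesimal point of $Q$ downwards, so the point stays in $Q$ and in the leaves already reached. Thus $r$ maps a neighbourhood of $o$ in $Q$ into $Q\cap W$. Apply $r$ to a short path in $Q$ from $o$ to another point of $Q\cap W$.

(2) For each nonempty $I\subset\{1,\dots,h\}$ we construct a continuous map
$$J_I\colon\textstyle\prod_{i\in I}(Q_i\cap W_i)\to Z$$
taking $(o,\dots,o)$ to $o$. It will be injective near that point, and it will send each infinitesimal tuple to a least upper bound of its entries.

If $|I|=1$, take the inclusion. Otherwise, choose $t$ such that the sectors indexed by $I$ do not all use the same leaf of $\mu_t$. Split $I=I_A\sqcup I_B$ according to the leaf used, and put $J_I=\mu_t(J_{I_A},J_{I_B})$. By Lemma 4.5(3), near the base point $J_{I_A}$ and $J_{I_B}$ take values in the first and second leaf of $\mu_t$, respectively. So $J_I$ is injective near the base point. The least upper bound property follows from Lemma 4.5(2).

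Taking $I=\{1,\dots,h\}$ embeds a cube of dimension $\sum d_i$ in $Z$. Now apply Theorem 2.1. ∎

**Corollary 4.8.** *There are at most $2^n$ tangency classes of decompositions at $o$.*

*Proof.* Let $\mu_1,\dots,\mu_m$ be pairwise non-tangent, with leaves $A_t,B_t$. Call a sector *nontrivial* if it contains an infinitesimal point $z\neq o$ of some $n$-cell through $o$. By Lemma 4.7 there are at most $n$ nontrivial sectors.

Let $t\ne t'$. Up to exchanging the letters $A$ and $B$, some $n$-cell $Q$ has an infinitesimal point $z\in A_t\setminus A_{t'}$. Then $r_{B_{t'}}z\ne o$ lies in $Q\cap A_t\cap B_{t'}$. For each remaining index in turn, apply one of its two retractions which does not send the current point to $o$. We reach a nontrivial sector which uses $A_t$ and $B_{t'}$.

So $t$ is determined by recording, for each nontrivial sector, whether it uses $A_t$ or $B_t$. Hence $m\le2^n$. ∎

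## 5. Rigidity of coarse splittings

Let $Z_0$ be the asymptotic cone with constant base point $y_0$ and scales $\lambda_k=k$, and let $o$ be its base point. The group $\operatorname{Isom}(Y)$ acts on $Z_0$ and fixes $o$. Unless another point is specified, tangency of splittings refers to the induced decompositions of $Z_0$ at $o$.

Fix a flat $F=F_1\times\dots\times F_l$, where $F_j$ is a flat of the de Rham factor $Y_j$. It is a rectangle for every standard splitting. So is each of its images under $\operatorname{Isom}(Y)$.

### 5.1. Comparing two splittings

In the next lemma we locate points as coarse intersections of quasiflats, as in [KKL] and [Hua, §5].

**Lemma 5.1.** *Let $\mu$ be a splitting, $Q$ a quasiflat, and $G\le\operatorname{Isom}(Y)$ a finite index subgroup. Suppose that $gQ$ is a $\mu$-rectangle for every $g\in G$. Then for every $L$ there is $D$ such that $d(\mu,\nu)\le D$ for every $L$-splitting $\nu$ which is tangent to $\mu$ along all $(gQ)_\omega$, $g\in G$.*

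*Proof.* All constants may depend on $Y,\mu,Q,G$ and $L$, but on nothing else.

By Proposition 4.2, the sets $gQ$ are uniform $\mu$-rectangles. By Lemma 2.4, the sets $\mu(gQ\times hQ)$ are uniform retracts for $g,h\in G$. Lemma 4.6 and Corollary 4.3 now give a constant $c$ with
$$\nu(gQ\times hQ)\subset N_c\big(\mu(gQ\times hQ)\big)\qquad(g,h\in G).$$

Let $Q_j=g_jQ$ be the quasiflats from Corollary 3.3. Given $y,y'\in Y$, choose $g,h\in G$ with $gy_0\approx y$ and $hy_0\approx y'$. For every $j$, the point $y$ is uniformly close to $gQ_j$, and $y'$ is uniformly close to $hQ_j$. So $w=\nu(y,y')$ is uniformly close to $\mu(gQ_j\times hQ_j)$.

It follows that $\mu(w,y)$ is uniformly close to $\mu(gQ_j\times gQ_j)$, and hence to $gQ_j$, for every $j$. By the choice of the $Q_j$, we get $\mu(w,y)\approx y$. Thus $d_A(w,y)$ is uniformly bounded. In the same way, $\mu(y',w)\approx y'$, so $d_B(w,y')$ is uniformly bounded. Therefore $w\approx\mu(y,y')$. ∎

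### 5.2. Splittings with a rectangle

**Proposition 5.2.** *For every $L$ there is $D=D(Y,L)$ with the following property. If some quasiflat is a rectangle for an $L$-splitting $\mu$, then $d(\mu,\nu)\le D$ for some standard splitting $\nu$.*

*Proof.* It suffices to find a standard $\nu$ with $d(\mu,\nu)<\infty$. Indeed, $\mu$ and $\nu$ then agree on $Z_0$. Lemma 5.1, applied to $\nu$, $F$ and $\operatorname{Isom}(Y)$, gives a bound depending only on $Y$, $L$ and $\nu$, and there are finitely many $\nu$. So from now on constants may depend on $\mu$ and on the given rectangle $Q$.

Let $G\le\operatorname{Isom}(Y)$ be the stabilizer of the tangency class of $\mu$. It has finite index by Corollary 4.8. For $g\in G$, the quasiflat $gQ$ is a rectangle for $g\mu$, and $g\mu$ is tangent to $\mu$. By Lemma 4.6 and Corollary 4.3, $gQ$ is a rectangle for $\mu$. So Lemma 5.1 applies and bounds $d(g\mu,\mu)$ uniformly:
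$$g\,\mu(x,y)\approx\mu(gx,gy)\qquad(g\in G,\ x,y\in Y).\tag{5.3}$$

In particular, $d_B(gx,gy)\asymp d_B(x,y)$ uniformly, because $d_B(x,y)\asymp d(\mu(x,x),\mu(x,y))$. It follows that the maps
$$h_g(y)=\mu(y,gy),\qquad g\in G,$$
are quasi-isometric embeddings with uniform constants.

If $B$ is bounded, $\mu$ is at finite distance from the splitting $Y\times\{\mathrm{pt}\}$. So assume that $B$ is unbounded. Put $\mathcal B=\mu(\{y_0\}\times Y)$ and $M=\Lambda(\mathcal B)$. By (5.3), each $g\mathcal B$ with $g\in G$ is at finite Hausdorff distance from $\mathcal B$. So $M$ is nonempty and $G$-invariant. Let $Y=Y_M\times Y'$ be given by Lemma 3.1.

**Claim.** *Let $Q'$ be a $G$-translate of $Q$. Let $x_k\in Q'$ and $y_k=\mu(x_k,y_0)$, and suppose $\lim_kd(y_0,y_k)=\infty$. Then $\lim_kd_M(y_0,y_k)/d(y_0,y_k)=0$.*

Choose $g_k\in G$ with $g_k^{-1}y_0\approx y_k$, and define $T$ as in Lemma 3.2. By that lemma, it suffices to show that $M$ lies in the closure of $T(\partial Y)$.

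Fix $x\in\mathcal B$. The constants implicit in $\approx$ below do not depend on $x$ or $k$. Since $x\approx\mu(y_0,x)$, relation (5.3) gives
$$g_k^{-1}x\approx\mu(x_k,w_k),\qquad\text{where } w_k=\mu(y_0,g_k^{-1}x).$$
The sequence $w_k$ is bounded, because $d(g_k^{-1}x,y_k)$ and $d_B(y_k,y_0)$ are bounded in $k$. As $Y$ is proper, $w=\lim_kw_k$ exists. Choose $g\in G$ and $x'\in Q'$ with $gx'\approx w$. For almost all $k$, relation (5.3) gives
$$h_g(\mu(x_k,x'))\approx\mu(x_k,gx')\approx g_k^{-1}x.$$
The point $\mu(x_k,x')$ is uniformly close to the rectangle $Q'$. So $x$ is uniformly close to $g_kh_g(Q')$ for almost all $k$. These sets are quasiflats with constants independent of $x$ and $k$.

Let $\epsilon>0$, and suppose that $d(y_0,x)$ is large in terms of $\epsilon$. By Theorem 2.2(2), for almost all $k$ there is $\xi_k\in\Lambda(h_g(Q'))$ with
$$d\big(x,[y_0,g_k\xi_k)\big)\le\epsilon\, d(y_0,x).$$
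By Theorem 2.2(1), the points $\xi_k$ have a limit $\xi$ in the Tits metric. Then $\lim_kg_k\xi_k=T\xi$, so
$$d\big(x,[y_0,T\xi)\big)\le\epsilon\, d(y_0,x).$$
Now let $x$ tend to a point $\eta\in M$ and let $\epsilon\to0$. By convexity of the metric, the corresponding points $T\xi$ converge to $\eta$. This proves the claim.

Let $\nu$ be the standard splitting $Y'\times Y_M$, and let $A',B'$ be its leaves through $o$ in $Z_0$. Let $A,B$ now denote the leaves of $\mu$ through $o$.

A point of $Q'_\omega\cap A$ other than $o$ is represented by a sequence $(y_k)$ as in the claim. So $Q'_\omega\cap A\subset A'$. A point of $B$ other than $o$ is represented by a sequence in $\mathcal B$ whose limit lies in $M\subset\partial Y_M$. The $Y'$-coordinates of this sequence therefore grow sublinearly, and so $B\subset B'$.

Thus $\mu$ and $\nu$ are tangent along every $G$-translate of $Q$. By Lemma 5.1, $d(\mu,\nu)<\infty$. ∎

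### 5.3. Producing a rectangle

**Proposition 5.4.** *The flat $F$ is a rectangle for every splitting $\mu$.*

*Proof.* Let $\mu$ be an $L$-splitting, given by $\phi$. Let $\Omega\subset F_\omega\subset Z_0$ be the open set of points $z$ such that $\mu(z',z'')\in F_\omega$ for all $z',z''\in F_\omega$ near $z$. We will show that $\Omega=F_\omega$. Then $o\in\Omega$, and Corollary 4.3 finishes the proof.

**Claim 1.** *$\Omega$ is nonempty.*

Write the decomposition of $Z_0$ as $A_\omega\times B_\omega$. At each $z=(a,b)\in F_\omega$, the local fundamental class of $F_\omega$ is a nonzero tensor in
$$H_*(A_\omega,A_\omega\setminus\{a\})\otimes H_*(B_\omega,B_\omega\setminus\{b\}).$$
Choose $z$ so that its rank $r$ is minimal, and write it as $\sum_{i=1}^r\alpha_i\otimes\beta_i$.

For $(a',b')$ near $z$, the sum $\sum\alpha_i(a')\otimes\beta_i(b')$ is the local fundamental class if $(a',b')\in F_\omega$, and is zero otherwise. In the first case, minimality of $r$ shows that both families $\alpha_i(a')$ and $\beta_i(b')$ are independent. So if $(a',b')$ and $(a'',b'')$ lie in $F_\omega$ near $z$, then $\sum\alpha_i(a')\otimes\beta_i(b'')\ne0$. Hence $(a',b'')\in F_\omega$, and $z\in\Omega$.

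A *box* of radius $t>0$ is a product of closed balls of radius $t$ in the factors $(F_j)_\omega$.

**Claim 2.** *If $K\subset\Omega$ is a box, there is a unique standard $\nu$ with $\mu=\nu$ on $K\times K$.*

Uniqueness holds because each $F_j$ has positive dimension. For existence, write $K$ as the limit of boxes $K_k\subset F$. Cover $K$ by finitely many small balls and apply Corollary 4.3 to each. We obtain $s,c>0$ such that, for almost all $k$,
$$\mu(y,y')\in N_c(F)\quad\text{whenever } x\in K_k\text{ and } y,y'\in F\cap B(x,s\lambda_k).\tag{5.5}$$

We assert that there is $D_1=D_1(Y,L)$ with the following property. For every $R$ and almost all $k$, each $x\in K_k$ has a standard splitting $\nu_x$ which is within $D_1$ of $\mu$ on $B(x,R)\times B(x,R)$.

To see this, take any sequence $x_k\in K_k$, and choose isometries $g_k$ with $g_kx_k$ bounded. Form the ultralimit of the maps $\phi\circ g_k^{-1}$ *without rescaling*, basing the targets at $\phi(x_k)$. Since $Y$ is proper, this limit is a $2L$-splitting $\mu_\infty$ of $Y$. By (5.5), the flat $\lim_kg_kF$ is a rectangle for $\mu_\infty$. So Proposition 5.2 gives a standard $\nu$ with $d(\mu_\infty,\nu)\le D(Y,2L)$.

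On any fixed ball, $g_k\mu$ is within a constant depending only on $L$ of $\mu_\infty$ for almost all $k$, as one checks on a finite net. Hence the standard splitting $g_k^{-1}\nu$ serves for $x_k$, for almost all $k$, with a constant $D_1(Y,L)$. If the assertion failed for some $R$, a sequence of exceptional points $x_k$ would contradict this.

Two different standard splittings differ by at least $R-1$ on some pair of points of any ball of radius $R-1$ centred in $F$. So for $R>2D_1+2$, the splitting $\nu_x$ is unique and locally constant in $x$. It is therefore constant on $K_k$. For almost all $k$ it equals one splitting $\nu$, say $Y=Y'\times Y''$. By uniqueness, $\nu$ does not depend on $R$.

Suppose $y,y'\in K_k$ lie in one $Y'$-fibre. Cut $[y,y']\subset K_k$ into at most $d(y,y')/R+1$ pieces of length at most $R$. The endpoints $w,w'$ of a piece satisfy $\mu(w',w)\approx\nu(w',w)=w'$. So $d_B(w,w')\le D_2$, where $D_2$ does not depend on $R$. Hence
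$$d_B(y,y')\le D_2\big(d(y,y')/R+1\big).$$
Pass to the cone, and then let $R\to\infty$. We find that $\pi_B$ is constant on the intersection of $K$ with each $Y'_\omega$-fibre. Likewise $\pi_A$ is constant on its intersection with each $Y''_\omega$-fibre. So for $z,z'\in K$, the point $\nu(z,z')\in K$ has coordinates $(\pi_Az,\pi_Bz')$. This proves Claim 2.

Fix a point of $\Omega$. Let $t>0$ be the supremum of the radii of the boxes centred there which lie in $\Omega$. Suppose $t<\infty$, and let $K$ be the box of radius $t$. By Claim 2 and continuity, $\mu=\nu$ on $K\times K$ for one standard $\nu$.

Let $z\in K$. We apply Section 4 at the point $z$. Let $A,B$ and $A',B'$ be the leaves of $\mu$ and $\nu$ through $z$. Since $\mu=\nu$ on $K\times K$, we have
$$K\cap A'\subset A,\qquad K\cap B'\subset B.$$
These two sets are products of balls containing $z$, of dimensions $p$ and $q$ with $p+q=n$. So the sectors $A\cap A'$ and $B\cap B'$ contain cubes of dimensions $p$ and $q$ in $F_\omega$, arbitrarily near $z$. By Lemma 4.7, neither $F_\omega\cap A\cap B'$ nor $F_\omega\cap B\cap A'$ contains an infinitesimal point other than $z$.

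If $w\in F_\omega\cap A$ is infinitesimal, then $r_{B'}w\le w$ lies in $F_\omega\cap A\cap B'$. So $r_{B'}w=z$, that is, $w\in A'$. Similarly $F_\omega\cap B\subset B'$ near $z$. Thus $\mu$ and $\nu$ are tangent along $F_\omega$ at $z$. As $\nu(F_\omega\times F_\omega)=F_\omega$, Lemma 4.6 gives $z\in\Omega$.

So the compact set $K$ lies in the open set $\Omega$, contradicting the choice of $t$. Hence $\Omega=F_\omega$. ∎

*Proof of Theorem 1.2.* A bounded admissible space is a point, and then there is nothing to prove. Otherwise, Propositions 5.4 and 5.2 give a standard splitting $Y=Y_A\times Y_B$ within distance $D(Y,L)$ of the splitting $\mu$ defined by $\phi$. Write $y_0=(u_0,v_0)$, and put
$$f_A(u)=\pi_A(u,v_0),\qquad f_B(v)=\pi_B(u_0,v).$$
Since $(u,v_0)\approx\mu((u,v),y_0)$, we have $f_A(u)\approx\pi_A(u,v)$. Similarly $f_B(v)\approx\pi_B(u,v)$. So $\phi$ is uniformly close to $f_A\times f_B$. This product is therefore a uniform quasi-isometry, and hence so are its factors. ∎

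## 6. The de Rham decomposition and CAT(0) groups

*Proof of Theorem 1.3.* Write $X=E\times\bar X$ and $Y=E'\times\bar Y$, where $E$ and $E'$ are the Euclidean factors. The two spaces have the same rank, which we may assume to be positive.

We first treat the Euclidean factors. Apply Corollary 3.3 to a flat of $\bar X$. This gives flats $F_1,\dots,F_N$ of $X$ such that each set $\bigcap_jN_R(F_j)$ lies in a bounded neighbourhood of an $E$-fibre. (If $\bar X$ is a point, take $F_1=X$.) Given $x\in X$, move these flats by one isometry so that they all pass uniformly close to $x$.

For a translation $\tau$ of $E'$, the quasiflat $\tau f(F_j)$ is at finite distance from $f(F_j)$. Apply Proposition 4.2 to the splitting $Y\times\{\mathrm{pt}\}$, with $\Sigma=f(F_j)$. It shows that $\tau f(F_j)$ lies in a neighbourhood of $f(F_j)$ whose radius does not depend on $\tau$ or $x$.

So the $E'$-fibre through $f(x)$ lies in a uniform neighbourhood of every $f(F_j)$. A quasi-inverse of $f$ therefore maps it into a uniform neighbourhood of the $E$-fibre through $x$. By symmetry, $f$ maps $E$-fibres uniformly close to $E'$-fibres in Hausdorff distance. Hence $m=m'$, and $f$ descends to a uniform quasi-isometry $\bar X\to\bar Y$.

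Let $\phi\colon\bar Y\to\bar X$ be a quasi-inverse of this map. For each $i$, apply Theorem 1.2 to $\bar X=X_i\times\prod_{j\ne i}X_j$. We find that $\mathrm{pr}_i\circ\phi$ factors, up to uniform error, through a quasi-isometry $\prod_{j\in I}Y_j\to X_i$ for some set $I$.

The set $I$ is nonempty because $X_i$ is unbounded. It has only one element, since otherwise Theorem 1.2 would give a nontrivial splitting of the irreducible admissible space $X_i$. Write $I=\{\sigma(i)\}$. The map $\sigma$ is injective because $\phi$ has coarsely dense image. It is surjective because $\phi$ is unbounded on every $Y_j$-fibre. Taking quasi-inverses gives the maps $f_i$. ∎

The last lemma is well known. We include its proof for completeness.

**Lemma 6.1.** *If $\Gamma$ acts geometrically on a proper CAT(0) space $X$, then $X$ has a minimal nonempty closed convex $\Gamma$-invariant subset $X_0$. Every such subset is admissible.*

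*Proof.* All nonempty invariant sets meet a fixed compact set, so Zorn's lemma gives $X_0$. It remains to exclude a point $\xi\in\partial X_0$ fixed by $\operatorname{Isom}(X_0)$.

Let $c$ be a ray in $X_0$ to $\xi$, and choose $\gamma_k\in\Gamma$ with $\gamma_kc(k)$ bounded. Each element $s$ of a finite generating set has bounded displacement along $c$. So its conjugates $\gamma_ks\gamma_k^{-1}$ range over a finite set. After passing to a subsequence, they do not depend on $k$.

The elements $\gamma_k^{-1}\gamma_1$ are then central, and they move $c(0)$ to points converging to $\xi$. By minimality, central elements have constant displacement on $X_0$. So they are translations of the Euclidean factor [BH, II.6.15]. Thus $\xi$ lies in the boundary of that factor. A point reflection of the factor moves $\xi$, which is a contradiction. ∎

*Proof of Corollary 1.4.* The "if" direction is clear. Conversely, suppose that $\Gamma$, and hence $X_0$, is quasi-isometric to a product of two unbounded spaces. If $X_0$ has no Euclidean factor, apply Theorem 1.2. If it has one, then it is already a product of two unbounded spaces unless $X_0=\mathbb R$. That case cannot occur. Both coarse factors are unbounded and coarsely connected, so the asymptotic cone of their product contains a square. ∎

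*Proof of Corollary 1.5.* Choose minimal spaces for the three groups. The product of two of them is a minimal space for the product group, and so is admissible. By Theorem 1.3, the Euclidean dimension and the multiset of quasi-isometry types of the irreducible factors are quasi-isometry invariants. Both are additive under products, so the contribution of $\Delta$ cancels. ∎

## References

[AW] R. Azencott, E. Wilson, *Homogeneous manifolds with negative curvature I*, Trans. Amer. Math. Soc. 215 (1976).

[Bal] W. Ballmann, *Nonpositively curved manifolds of higher rank*, Ann. of Math. 122 (1985).

[BB] W. Ballmann, S. Buyalo, *Periodic rank one geodesics in Hadamard spaces*, Contemp. Math. 469 (2008).

[BH] M. Bridson, A. Haefliger, *Metric spaces of non-positive curvature*, Springer, 1999.

[BKS] M. Bestvina, B. Kleiner, M. Sageev, *Quasiflats in CAT(0) 2-complexes*, Algebr. Geom. Topol. 16 (2016).

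[BL] A. Balser, A. Lytchak, *Centers of convex subsets of buildings*, Ann. Global Anal. Geom. 28 (2005).

[BS] K. Burns, R. Spatzier, *Manifolds of nonpositive curvature and their buildings*, Publ. Math. IHÉS 65 (1987).

[CM] P.-E. Caprace, N. Monod, *Isometry groups of non-positively curved spaces: structure theory*, J. Topol. 2 (2009).

[CS] P.-E. Caprace, M. Sageev, *Rank rigidity for CAT(0) cube complexes*, Geom. Funct. Anal. 21 (2011).

[GS] D. Guralnik, E. Swenson, *A 'transversal' for minimal invariant sets in the boundary of a CAT(0) group*, Trans. Amer. Math. Soc. 365 (2013).

[Has] J. Hashimoto, *On direct product decomposition of partially ordered sets*, Ann. of Math. 54 (1951).

[Hua] J. Huang, *Top dimensional quasiflats in CAT(0) cube complexes*, Geom. Topol. 21 (2017); arXiv:1410.8195.

[KKL] M. Kapovich, B. Kleiner, B. Leeb, *Quasi-isometries and the de Rham decomposition*, Topology 37 (1998).

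[KLa] B. Kleiner, U. Lang, *Higher rank hyperbolicity*, Invent. Math. 221 (2020); arXiv:1810.12994.

[Kle] B. Kleiner, *The local structure of length spaces with curvature bounded above*, Math. Z. 231 (1999).

[KLe] B. Kleiner, B. Leeb, *Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings*, Publ. Math. IHÉS 86 (1997).

[Mar] A. Margolis, *Discretisable quasi-actions I: Topological completions and hyperbolicity*, arXiv:2207.04401.

[PS] P. Papasoglu, E. Swenson, *Boundaries and JSJ decompositions of CAT(0)-groups*, Geom. Funct. Anal. 19 (2009).

[Ric] R. Ricks, *Boundary conditions detecting product splittings of CAT(0) spaces*, Groups Geom. Dyn. 14 (2020).
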